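\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{condition}{Condition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ep}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}

\title{On frequentist coverage of Bayesian credible sets\\ when the dimension is proportional to the sample size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Bayesian inference in logistic, probit and other log-concave regression models with Gaussian covariates, when the number $p$ of regressors is proportional to the sample size $n$ and no sparsity is assumed. In this regime the posterior does not contract, and the maximum likelihood estimator can be biased or fail to exist. We show that ordinary credible sets for the coefficients of interest are nevertheless valid confidence sets, provided that the other coefficients receive a mixture of Zellner $g$-priors. We prove a finite sample Bernstein--von Mises theorem and a bound on the coverage error of credible rectangles. For a fixed number of coefficients of the usual size $n^{-1/2}$, the error is $O(n^{-1/2}\log^2 n)$. The covariance matrix of the regressors may be arbitrary and unknown if $p/n$ stays below one. If it is known, $p$ may exceed $n$. The credible rectangles are also efficient: no choice of center allows them to be shortened by a constant factor without losing coverage.
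\end{abstract}

\section{Introduction}

A posterior distribution is attractive as a measure of uncertainty because it handles nuisance parameters by integration, with no separate estimate of bias or variance. In regular models of fixed dimension, the Bernstein--von Mises (BvM) theorem shows that this agrees with frequentist inference \cite[Chapter 10]{vdV}. Much effort has gone into finding how far the agreement extends as the dimension $p$ grows with the sample size $n$; see \cite{Bontemps,Ghosal,Katsevich1,Spokoiny}, and \cite{CN} for nonparametric models. Yano and Kato \cite{YK} made the question quantitative by bounding coverage errors of credible rectangles under a Gaussian quasi-likelihood. In these results the posterior contracts, the prior is asymptotically negligible, and the posterior is centered at a classical efficient estimator.

These three properties fail when $p/n$ stays away from zero and the likelihood is not Gaussian. In logistic regression the maximum likelihood estimator (MLE) is then inflated by a constant factor, and its variance is not the inverse Fisher information \cite{SC}. Beyond a threshold for $p/n$, which is at most $1/2$, it does not exist \cite{CS}. The posterior does not contract, and its marginals retain the influence of the prior \cite{SS}. Valid confidence intervals are obtained by rescaling an estimator, with constants that come from a system of state evolution equations or from specially derived adjustments \cite{Bellec,SC,ZSC}. This leaves two questions. Is there a prior under which unadjusted credible intervals have the right coverage in this regime? And how short can a valid interval be?

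This paper answers both questions for Gaussian designs and coefficients that are not too large. The prior is diffuse on the coefficients of interest. Given these, the other coefficients follow Zellner's $g$-prior \cite{Zellner}, with an almost arbitrary hyperprior on $g$. We show that the marginal posterior is close in total variation to a Gaussian distribution, and that this Gaussian distribution also describes the sampling error of its own center. Credible rectangles therefore have the nominal coverage, up to an error that is polynomially small in $n$. No knowledge of the signal strength is needed, and the existence threshold of the MLE plays no role. The variance in the theorem is determined by the overlap between an oracle posterior mean and the truth. We show that it is the efficiency bound of the problem.

The proof has three ingredients. (i) The design is rotation invariant after a change of coordinates, so a fixed coefficient vector can be compared with a draw from the $g$-prior. (ii) Under that prior, the coefficients of interest form a uniformly random projection of a log-concave posterior. We prove a local limit theorem for such projections, with a relative error bound. (iii) The density in this limit theorem is also the likelihood ratio between the frequentist and the Bayesian laws of the data. The same estimate therefore carries the approximation from one law to the other.

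\subsection{Literature review and contributions}

For generalized linear models, the joint posterior satisfies the BvM theorem when $p^2=o(n)$ up to logarithmic factors \cite{Katsevich1}, and this order cannot be improved for the Laplace approximation \cite{Katsevich2}. Larger $p$ has been treated under sparsity \cite{CSV,LiLu,Yang}. The high-dimensional central limit theorem used in \cite{YK} has recently been made sharp \cite{AL,CCKK,LM}. It concerns sums of independent vectors, and so does not apply to the posterior means that arise here.

The closest work is that of S\'aenz and Sur \cite{SS}. For isotropic Gaussian designs with $p/n\to\kappa$ and a fixed strongly log-concave product prior, they show that posterior marginals converge to Gaussian tilts of the prior. The mean of the tilt is a multiple of the true coefficient plus noise, with constants given by fixed point equations. They also show numerically that a function of the posterior mean can outperform the debiased MLE, and they point to the design of priors for short credible intervals as a possible use of their results. We give a prior for which the tilt is correctly centered and scaled, whatever the true coefficient vector. We also allow an unknown covariance matrix, obtain finite sample bounds, and prove optimality. The Bayes-optimal analysis of \cite{BKMMZ} assumes that the coefficients are drawn from the prior, whereas they are fixed here. To our knowledge, no earlier BvM theorem or frequentist coverage result covers these models with $p$ proportional to $n$ and no sparsity.

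Several tools are borrowed. The decomposition of an equivariant estimator into a multiple of the truth and spherical noise is used for the MLE in \cite{ZSC}. Exchanging the truth with a posterior draw is the Nishimori identity, as in \cite{BKMMZ}, and log-concavity is used to control overlaps in \cite{BPS}. Gaussianity of random projections goes back to Sudakov \cite{Sudakov}, and our second moment calculation follows the method of Hall and Li \cite{HL}. The moment statistic that identifies the signal strength is of the type in \cite{CLM,Dicker}, and it enters a standard testing argument \cite{GV}. A prior that treats the coordinate of interest separately, after orthogonalization, appears in \cite{Yang} for sparse linear regression.

\subsection{Organization and notation}

Section \ref{sec:main} states the coverage bound and the BvM theorem. Section \ref{sec:app} gives applications, including efficiency and simultaneous inference on all coefficients. Section \ref{sec:proof} proves the main theorems, and the Appendix proves the results of Section \ref{sec:app}.

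We write $\|\cdot\|$ for the Euclidean or operator norm and $\|\cdot\|_{\TV}$ for total variation. The density of $\N(0,gI)$ is $\varphi_g$, in the dimension of its argument. Unless stated otherwise, the positive constants $c,C,c_1,c_2,\dots$, and those hidden in $O(\cdot)$ and $\lesssim$, depend only on $\kappa_0$, $C_1$ and the function $G$ introduced below. The values of $c$ and $C$ may change from line to line.

\section{Bayesian credible rectangles}\label{sec:main}

Let $X$ be an $n\times p$ matrix with independent $\N(0,\Sigma)$ rows $x_1,\dots,x_n$, where $\Sigma$ is positive definite. Given $X$, the responses are independent, and $Y_i$ has density
\begin{equation}
f(\,\cdot\mid x_i^\top\beta_0)
\end{equation}
with respect to a fixed measure. The family $f$ is known and $\beta_0\in\R^p$ is fixed and unknown. We fix $\kappa_0\in(0,1/2)$ and treat two cases together.
\begin{itemize}
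\item[(I)] $\Sigma$ is unknown, $\kappa_0\le p/n\le 1-\kappa_0$, and $M:=X^\top X$.
\item[(II)] $\Sigma$ is known, $\kappa_0\le p/n\le 1/\kappa_0$, and $M:=n\Sigma$.
\end{itemize}
\emph{All probabilities are conditional on the ancillary matrix $M$}, except in Corollary \ref{cor}.

Let $S\subset\{1,\dots,p\}$ be a given set of $k\ge1$ indices of interest, let $\bar S$ be its complement, and put $\Omega:=(M^{-1})_{SS}$. For a probability density $\pi$ on $\R^k$ and a distribution $\Pi_g$ on $(0,\infty)$, we use the prior
\begin{equation}\label{prior}
(\beta_S,g)\sim\pi\otimes\Pi_g,\qquad
\beta_{\bar S}\mid\beta_S,g\sim\N\big(-M_{\bar S\bar S}^{-1}M_{\bar SS}\beta_S,\ gM_{\bar S\bar S}^{-1}\big).
\end{equation}
This is the $g$-prior $\N(0,gM^{-1})$ with its marginal for $\beta_S$ replaced by $\pi$. It does not depend on the responses. Write $D$ for the data and $\Pi_S(\cdot\mid D)$ for the marginal posterior of $\beta_S$.

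For $x\in\R^S$ and $R>0$, define the rectangle
\[
I(x,R):=\{x'\in\R^S:|x'_j-x_j|\le R\,\Omega_{jj}^{1/2}\text{ for all }j\in S\}.
\]
Let $\hat\beta$ be the vector of coordinatewise posterior medians of $\beta_S$, and choose $\hat R_\alpha$ so that $\Pi_S\{I(\hat\beta,\hat R_\alpha)\mid D\}=1-\alpha$. Let $F(R):=\Pr\{N\in I(0,R)\}$ for $N\sim\N(0,\Omega)$. The following quantities describe the truth:
\[
\gamma_0^2:=\beta_0^\top M\beta_0/n,\qquad g_0:=n\gamma_0^2/p,\qquad \theta_0:=\Omega^{-1/2}\beta_{0,S}.
\]
Here $\gamma_0$ is the signal strength, and $\theta_0$ is $\beta_{0,S}$ in units of standard errors. We assume the following conditions, for a constant $C_1\ge1$.

\begin{condition}\label{c1}
For every $y$, the map $\eta\mapsto\log f(y\mid\eta)$ is twice continuously differentiable, with second derivative in $[-C_1,0]$.
\end{condition}

\begin{condition}\label{c2}
There is a function $t$ with values in $[-1,1]$ such that $G(\eta):=\Ep[t(Y_1)\mid x_1^\top\beta_0=\eta]$ is nondecreasing and not constant.
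\end{condition}

\begin{condition}\label{c3}
$C_1^{-1}\le\gamma_0\le C_1$.
\end{condition}

\begin{condition}\label{c4}
$\Pi_g([g_0,g_0+n^{-1/2}])\ge n^{-C_1}$.
\end{condition}

\begin{condition}\label{c5}
$\sup\pi\le C_1\pi(\beta_{0,S})$ and $\pi(\beta_{0,S})\sqrt{\det\Omega}\ge n^{-C_1k}$.
\end{condition}

In the spirit of \cite{YK}, we measure the variation of $\pi$ near the truth by
\[
\omega_\pi(R):=\sup\big\{|\pi(x)/\pi(\beta_{0,S})-1|:\|\Omega^{-1/2}(x-\beta_{0,S})\|\le R\big\}.
\]
For the constant $c_1$ in the theorems below, put
\[
\epsilon_n:=\omega_\pi\big(c_1\sqrt{k\log n}\big)+\big(\|\theta_0\|^2+k\log n\big)\frac{\sqrt k\,\log n}{\sqrt n}.
\]

\begin{theorem}[Coverage errors of credible rectangles]\label{thm1}
Under Conditions \ref{c1}--\ref{c5}, there is a constant $c_1$ such that, for all $n\ge3$ and $\alpha\in(0,1)$,
\[
\big|\Pr\{\beta_{0,S}\in I(\hat\beta,\hat R_\alpha)\}-(1-\alpha)\big|\le c_1\epsilon_n\sqrt{\log(ek)}.
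\]
Moreover, $c_1^{-1}F^{-1}((1-\alpha)/2)\le\hat R_\alpha\le c_1F^{-1}(1-\alpha/2)$ with probability at least $1-c_1\epsilon_n\sqrt{\log(ek)}/\min\{\alpha,1-\alpha\}$.
\end{theorem}

Since $\Omega_{jj}$ is of order $(\Sigma^{-1})_{jj}/n$, the rectangle has the parametric width.

\subsection{Discussions on conditions}

Conditions \ref{c1} and \ref{c2} hold for logistic and probit regression, with $t(y)=y$. They also hold for linear regression with $t(y)=\operatorname{sign}(y)$, if the errors have a known log-concave density whose logarithm has a bounded continuous second derivative. Poisson regression is excluded by the curvature bound.

Condition \ref{c3} is the usual scaling of the proportional regime. It puts no restriction on the pattern of the coefficients. Condition \ref{c4} holds for any fixed hyperprior with a positive continuous density, including the hyper-$g$ priors of \cite{Liang}. Condition \ref{c5} and the term $\omega_\pi$ involve only the $k$ coefficients of interest. The prior on the other $p-k$ coefficients is far from flat, and it does not wash out.

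The bound does restrict the size of $\beta_{0,S}$. For fixed $k$, it requires $\|\theta_0\|=o(n^{1/4}/\sqrt{\log n})$. This includes the range $\|\theta_0\|=O(1)$ in which the debiased MLE is studied in \cite{ZSC}. If the eigenvalues of $\Sigma$ are bounded above and below, then $\|\beta_0\|=O(1)$, so all but $O(\sqrt n\log^2n)$ of the $p$ coefficients meet the requirement.

\subsection{Berry--Esseen type bounds on posterior distributions}

Let $\bar\beta_g$ be the posterior mean of $\beta$ under the prior $\N(0,gM^{-1})$, and define
\begin{equation}\label{oracle}
q:=\frac{\bar\beta_{g_0}^\top M\bar\beta_{g_0}}{pg_0},\qquad
\tilde\beta:=\frac{(\bar\beta_{g_0})_S}{q},\qquad
v:=g_0\,\frac{1-q}{q}.
\end{equation}
These quantities involve $g_0$, but not $\pi$ or $\Pi_g$. They serve only to describe the limit and are not used to compute the credible set. We will show that $q\in[c_2,1-c_2]$ with probability at least $1-C/n$, for a constant $c_2>0$. When this fails, we replace $q$ by $1/2$ in the definitions of $\tilde\beta$ and $v$.

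\begin{theorem}[Bernstein--von Mises theorem in proportional dimension]\label{thm2}
Under Conditions \ref{c1}--\ref{c5}, for all $n\ge3$,
\begin{align}
\Ep\big\|\Pi_S(\cdot\mid D)-\N(\tilde\beta,v\Omega)\big\|_{\TV}&\le c_1\epsilon_n,\label{bvm1}\\
\big\|\mathrm{Law}\big((v\Omega)^{-1/2}(\tilde\beta-\beta_{0,S})\big)-\N(0,I_k)\big\|_{\TV}&\le c_1\epsilon_n.\label{bvm2}
\end{align}
\end{theorem}

\begin{remark}[The role of the prior]
The proof makes the following outline precise. Under the prior $\N(0,g_0M^{-1})$, the posterior of $\theta=\Omega^{-1/2}\beta_S$ is close to $\N(z,g_0(1-q)I_k)$, where $z$ is the posterior mean. The sampling distribution of $z$ is close to $\N(q\theta_0,g_0q(1-q)I_k)$, so this posterior is not calibrated. Replacing the marginal prior $\N(0,g_0I_k)$ by a flat one turns it into $\N(z/q,vI_k)$, which is calibrated. This relies on using the right value $g_0$, and the hyperprior learns that value.
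\end{remark}

\begin{remark}[Critical dimension]
The condition $p^2=o(n)$ for the joint posterior is replaced by a condition on $k$ alone, namely $k^3=o(n)$ up to logarithmic factors. For the Gaussian linear model with unit noise variance in case (I), a direct calculation gives $q\approx g_0/(1+g_0)$. Then $v\approx1$ and $\tilde\beta$ is essentially the least squares estimator, as in the classical theorem.
\end{remark}

\section{Applications}\label{sec:app}

\subsection{Logistic and probit regression}

We first remove the conditioning on $M$ and take a standard prior.

\begin{corollary}\label{cor}
Assume Conditions \ref{c1} and \ref{c2}. Suppose that $\beta_0^\top\Sigma\beta_0$ and the eigenvalues of $(\Sigma^{-1})_{SS}$ lie in $[C_1^{-1},C_1]$. Let $\pi$ be the $\N(0,I_k)$ density, and let $\Pi_g$ have a positive continuous density on $(0,\infty)$. Then, unconditionally,
\[
\big|\Pr\{\beta_{0,S}\in I(\hat\beta,\hat R_\alpha)\}-(1-\alpha)\big|
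\le C\big(n\|\beta_{0,S}\|^2+k\log n\big)\frac{\sqrt{k\log(ek)}\,\log n}{\sqrt n},
\]
where $C$ may also depend on $\Pi_g$.
\end{corollary}

For fixed $k$ and $\|\beta_{0,S}\|=O(n^{-1/2})$, the error is $O(n^{-1/2}\log^2n)$. For example, this covers logistic regression with $p=0.9n$ and unknown $\Sigma$, where the data are linearly separable with probability tending to one. It also covers $p=10n$ when $\Sigma$ is known.

\subsection{Efficiency}

Fix $k$, $\alpha$ and $0<\rho<\gamma_*$, and let
\[
\Theta_n:=\big\{\beta:\|\Omega^{-1/2}\beta_S\|\le\log n,\ |(\beta^\top M\beta/n)^{1/2}-\gamma_*|\le\rho\big\}.
\]

\begin{proposition}\label{prop:eff}
(a) Suppose that Conditions \ref{c1}--\ref{c5} hold, and that $\epsilon_n\to0$, uniformly in $\beta_0\in\Theta_n$. Then, for every $\lambda\in(0,1)$ and every sequence of estimators $\check\beta_S$,
\[
\inf_{\beta_0\in\Theta_n}\Pr\{\beta_{0,S}\in I(\check\beta_S,\lambda\hat R_\alpha)\}\le F\big(\lambda F^{-1}(1-\alpha)\big)+o(1),
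\]
and the limit superior of the right-hand side is strictly less than $1-\alpha$.

(b) Assume Conditions \ref{c1}--\ref{c3}. Let $\check\beta$ be an estimator of $\beta_0$ such that $\check\beta(XB^{-1},Y)=B\check\beta(X,Y)$ whenever $B^\top MB=M$. Let $\vartheta$ be the angle between $\check\beta$ and $\beta_0$ in the inner product defined by $M$, with $\vartheta$ a right angle if $\check\beta=0$. Then, with probability at least $1-C/n$,
\[
g_0\tan^2\vartheta\ge v-C\sqrt{(\log n)/n}.
\]
\end{proposition}

Part (a) says that $v\Omega$ plays the role of the inverse Fisher information, among procedures that are valid given $M$. Part (b) applies to the MLE and to estimators penalized by a function of $\beta^\top M\beta$. By \eqref{decomp} below, after such an estimator is rescaled to remove its bias, its coordinates in $S$ have approximate covariance $(g_0\tan^2\vartheta)\Omega$. Thus the credible interval is asymptotically no longer than the interval based on the debiased MLE of \cite{SC,ZSC}.

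\subsection{Simultaneous inference on all coefficients}

The prior \eqref{prior} depends on $S$, but the limits for all choices of $S$ can be computed from one posterior. Take the prior $\beta\mid g\sim\N(0,gM^{-1})$, $g\sim\Pi_g$, and let $\hat g$ be a posterior median of $g$. Put
\[
\hat q:=\bar\beta_{\hat g}^\top M\bar\beta_{\hat g}/(p\hat g),\qquad \hat v:=\hat g(1-\hat q)/\hat q,\qquad w_j:=(M^{-1})_{jj}^{1/2}.
\]
Let $r_\alpha$ be the $(1-\alpha)$-quantile of $\max_{j\le p}|N_j|/w_j$ for $N\sim\N(0,M^{-1})$. Define
\[
\mathcal C_\alpha:=\big\{\beta\in\R^p:|\beta_j-(\bar\beta_{\hat g})_j/\hat q|\le r_\alpha\hat v^{1/2}w_j\text{ for all }j\big\},
\]
with $\mathcal C_\alpha:=\R^p$ if $\hat q\notin(0,1)$. This rectangle is not a credible set of a single posterior. It combines the Gaussian limits of Theorem \ref{thm2} for the sets $S=\{j\}$.

\begin{proposition}\label{prop:all}
Under Conditions \ref{c1}--\ref{c4},
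\[
\big|\Pr(\beta_0\in\mathcal C_\alpha)-(1-\alpha)\big|\le C\Big(\max_{j\le p}\frac{|\beta_{0,j}|}{w_j}+\sqrt{\log n}\Big)\frac{\log n}{\sqrt n}.
\]
\end{proposition}

For well-conditioned $\Sigma$, the error vanishes as soon as $\max_j|\beta_{0,j}|=o(1/\log n)$.

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec:proof}

\subsection{Reduction to a rotation invariant experiment}

Define $b=T\beta=(\theta,\xi)\in\R^k\times\R^{p-k}$ by
\[
\theta:=\Omega^{-1/2}\beta_S,\qquad
\xi:=M_{\bar S\bar S}^{1/2}\big(\beta_{\bar S}+M_{\bar S\bar S}^{-1}M_{\bar SS}\beta_S\big).
\]
A subscript $S$ on a vector in these coordinates denotes its first $k$ entries. Since $\Omega^{-1}$ is the Schur complement of $M_{\bar S\bar S}$, we have $T^\top T=M$. In particular $b_0=T\beta_0=(\theta_0,\xi_0)$ satisfies $\|b_0\|^2=pg_0$. Under the prior, $\theta$ has density $\tilde\pi(\theta)=\pi(\Omega^{1/2}\theta)\sqrt{\det\Omega}$, and $\xi\mid\theta,g\sim\N(0,gI_{p-k})$.

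Put $W:=XT^{-1}$, so that $X\beta=Wb$. In case (I), given $M$, the matrix $W$ is uniform among $n\times p$ matrices with orthonormal columns. In case (II) it has independent $\N(0,1/n)$ entries, and $\|W\|\le C_0:=2+\kappa_0^{-1/2}$ with probability at least $1-e^{-n/2}$. We condition on this event from now on. This does not affect the posterior, changes probabilities by at most $e^{-n/2}$, and at most doubles any probability.

Let $P_b$ be the law of $D=(W,Y)$, with expectation $\Ep_b$, and let $\ell_D(b)$ be the log-likelihood. By Condition \ref{c1},
\begin{equation}\label{curv}
-LI\preceq\nabla^2\ell_D\preceq0,\qquad L:=C_1C_0^2.
\end{equation}
For an orthogonal $p\times p$ matrix $O$, write $O\cdot D:=(WO^\top,Y)$. Then $\ell_{O\cdot D}(Ob)=\ell_D(b)$, and $D\sim P_b$ implies $O\cdot D\sim P_{Ob}$. Call a vector statistic $u$ \emph{equivariant} if $u(O\cdot D)=Ou(D)$ for all $O$. Under $P_b$, its law is invariant under the orthogonal maps that fix $b$. Hence, for $b\neq0$,
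\begin{equation}\label{decomp}
u=a\,b+s\,\zeta,\qquad s\ge0,
\end{equation}
where $\zeta$ is uniform on the unit sphere of $b^\perp$ and independent of $(a,s)$. Call a statistic \emph{$S$-invariant} if it is unchanged by every $O$ that acts on $\xi$ alone.

Let $\mu_g$ be the posterior of $b$ under the prior $\N(0,gI_p)$. Its mean $m_g=T\bar\beta_g$ is equivariant. Put
\[
m:=m_{g_0},\qquad z:=m_S,\qquad \tilde\theta:=z/q,\qquad \sigma^2:=g_0(1-q),
\]
and note that $q=\|m\|^2/(pg_0)$. Finally, let
\[
\delta:=\sqrt{(k\vee1)(\log n)/n},\qquad A:=\|\theta_0\|^2+(k\vee1)\log n,\qquad r_n:=(\log n)^{-1/2}.
\]
The case $k=0$, in which $\theta$ is absent, is used only in the Appendix. We may assume that $\omega_\pi(c_1\sqrt{k\log n})\le1/2$ and that $A\delta\le c_0$ for a sufficiently small constant $c_0$, since otherwise the theorems are trivial. Then $n$ is large, $\delta$ is small and $A\le c_0\sqrt n$. ``With high probability'' means with $P_{b_0}$-probability at least $1-C/n$.

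\subsection{Supporting lemmas}

\begin{lemma}[Log-concave distributions]\label{lem:lc}
Let $\mu$ have density $e^{-V}$ on $\R^p$, with $\lambda I\preceq\nabla^2V\preceq\Lambda I$ and $\lambda>0$.
\begin{enumerate}
\item[(i)] We have $\mathrm{Var}_\mu(h)\le\lambda^{-1}\int\|\nabla h\|^2d\mu$ for smooth $h$, and $\mu(|h-\int h\,d\mu|>x)\le2e^{-\lambda x^2/2}$ for $1$-Lipschitz $h$.
\item[(ii)] $\Cov(\mu)\succeq\Lambda^{-1}I$.
\item[(iii)] The marginal density of $\mu$ on any $d$-dimensional subspace is at most $(\Lambda/2\pi)^{d/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the Bakry--\'Emery criterion with Herbst's argument \cite[Chapters 4 and 5]{BGL}. Part (ii) is the Cram\'er--Rao inequality for the location family. For (iii), the function $e^{-V(x)+\Lambda\|x\|^2/2}$ is log-convex, and integrals of log-convex functions are log-convex. So the marginal density $\psi$ satisfies $\psi(x)\ge\psi(x_0)e^{-\Lambda\|x-x_0\|^2/2}$, where $x_0$ is its mode. Now integrate over $x$.
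\end{proof}

We use three further known facts. Nazarov's inequality \cite{Nazarov} shows that $F$ is Lipschitz with constant $C\sqrt{\log(ek)}$. By \cite{DF}, the first $k$ coordinates of a uniform unit vector in $\R^d$ are within $2(k+3)/(d-k-3)$ of $\N(0,I_k/d)$ in total variation, for $k\le d-4$. Next, let $E$ be a uniform $p\times k$ matrix with orthonormal columns, and let $x_1,\dots,x_r\in\R^p$ have a nonsingular Gram matrix $p\Gamma$. If $k+r\le p$, then $E^\top(x_1,\dots,x_r)$ has density
\begin{equation}\label{haar}
d_r(\Gamma;B)=c_{p,k,r}\,(\det\Gamma)^{-k/2}\det\big(I_r-p^{-1}\Gamma^{-1}B^\top B\big)^{(p-k-r-1)/2}
\end{equation}
on the set $\{B\in\R^{k\times r}:B^\top B\prec p\Gamma\}$; see \cite[Proposition 7.3]{Eaton}. The constant equals $(\pi p)^{-kr/2}$ times the product over $0\le i<r$ of the ratios of the gamma function at $(p-i)/2$ and at $(p-k-i)/2$. For $r\le3$ and $k\le p/2$, Stirling's formula gives $c_{p,k,r}=(2\pi)^{-kr/2}e^{O(k^2/p)}$.

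The next lemma is the main estimate.

\begin{lemma}[Local limit theorem for random marginals]\label{lem:marg}
Fix $K\ge1$, and let $m\in\R^p$ and $\sigma>0$ be nonrandom, with $\|m\|^2/p$ and $\sigma^2$ in $[K^{-1},K]$. Let $\mu$ be a mixture of distributions $\mu'$, each of which satisfies the hypothesis of Lemma \ref{lem:lc} with $\lambda=K^{-1}$ and $\Lambda=K$, together with
\[
\Big\|\int b\,d\mu'-m\Big\|\le K\delta\sqrt p,\qquad \big|p^{-1}\tr\Cov(\mu')-\sigma^2\big|\le K\delta.
\]
Let $E$ be as above, and let $\psi_E$ be the density of $E^\top(b-m)$ when $b\sim\mu$ and $E$ is held fixed. If $c_0$ is small enough, then for almost every $z$ with $\|z\|^2\le KA$ and every $u$ with $\|u\|^2\le KA$,
\[
\Ep\bigg[\Big(\frac{\psi_E(u)}{\varphi_{\sigma^2}(u)}-1\Big)^2\,\Big|\,E^\top m=z\bigg]\le CA^2\delta^2.
\]
Here the constants also depend on $K$.
\end{lemma}

\begin{proof}
Let $x,x'$ be independent copies of $b-m$. Let $p\Gamma$ be the Gram matrix of $(m,x,x')$, and put $\Gamma_0:=\mathrm{diag}(\|m\|^2/p,\sigma^2,\sigma^2)$ and $\Delta:=\|\Gamma-\Gamma_0\|$. Apply Lemma \ref{lem:lc}(i), within each component, to $\|b-\int b\,d\mu'\|$, to $\ip{x}{m}$, and to $\ip{x}{x'}$ given $x'$. This yields
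\begin{equation}\label{gram}
\Pr(\Delta>C\delta+s)\le Ce^{-cps^2},\qquad 0\le s\le1.
\end{equation}
We also need a bound on negative moments. By Lemma \ref{lem:lc}(iii) and the volume of the Euclidean ball, the distance from $x$ to a fixed subspace of dimension at most two is below $s\sqrt p$ with probability at most $(Cs)^{p-2}$, for $s\le1$. The determinant $\det\Gamma$ is the product of the squared successive distances, each divided by $p$. As $4k\le p-2$, it follows that
\begin{equation}\label{negmom}
\Ep(\det\Gamma)^{-k}\le C^k.
\end{equation}
The same bound holds for the principal minor corresponding to $(m,x)$.

Let $d_1(z)$, $d_2(z,u)$ and $d_3(z,u,u')$ denote the densities \eqref{haar} for $m$, $(m,x)$ and $(m,x,x')$, respectively. Put
\[
R_2(x):=\frac{d_2(z,u)}{d_1(z)\varphi_{\sigma^2}(u)},\qquad
R_3:=\frac{d_3(z,u,u)}{d_1(z)\varphi_{\sigma^2}(u)^2}.
\]
We claim that the conditional expectation in the lemma is at most
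\begin{equation}\label{replica}
\Ep\,[R_3-R_2(x)-R_2(x')+1].
\end{equation}
Indeed, replace $\psi_E(u)$ by its average over a small ball around $u$. Its first two conditional moments are then the averages of $\Ep\, d_2/d_1$ and $\Ep\, d_3/d_1$ over that ball and over its square. As the ball shrinks, these converge by \eqref{negmom} and dominated convergence. Since $\psi_E$ is continuous, Fatou's lemma proves the claim.

Choose a constant $c'>0$ so that $\Delta\le c'$ implies $\Gamma\succeq\Gamma_0/2$. On this event the eigenvalues of $p^{-1}\Gamma^{-1}B^\top B$, with $B=(z,u,u)$, are $O(A/p)$. Expanding the determinant in \eqref{haar} gives
\begin{equation}\label{gaussdens}
d_r(\Gamma;B)=(2\pi)^{-kr/2}(\det\Gamma)^{-k/2}\exp\big\{-\tfrac12\tr(\Gamma^{-1}B^\top B)+O(A^2/p)\big\}
\end{equation}
for $r=3$, and likewise for $r=1,2$. Expanding the logarithm of \eqref{gaussdens} around $\Gamma_0$, we obtain
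\[
\log R_3=\tfrac12\tr\big[(\Gamma-\Gamma_0)(\Gamma_0^{-1}B^\top B\Gamma_0^{-1}-k\Gamma_0^{-1})\big]+O(A\Delta^2+A^2/p).
\]
The linear term is $O(A\Delta)$. Because $\Gamma_0$ is diagonal, it equals
\[
l(x)+l(x')+\sigma^{-4}\|u\|^2\ip{x}{x'}/p,
\]
where $l(x)$ is the linear term in the corresponding expansion of $\log R_2(x)$.After exponentiation, the terms $l(x)$ and $l(x')$ cancel in \eqref{replica}. On $\{\Delta\le c'\}$ the integrand is therefore
\[
\sigma^{-4}\|u\|^2\ip{x}{x'}/p+O\big((A^2\Delta^2+A^2/p)e^{CA\Delta}\big).
\]
The remainder has expectation $O(A^2\delta^2)$ on this event, by \eqref{gram}, $A\delta\le1$ and $\delta\gtrsim p^{-1/2}$. For the first term, $\Ep\ip{x}{x'}/p=\|\Ep x\|^2/p\le K^2\delta^2$, and restriction to $\{\Delta\le c'\}$ changes this by $O(e^{-cp})$.

Finally, $R_3\le e^{CA}(\det\Gamma)^{-k/2}$ always holds, and similarly for $R_2$. By the Cauchy--Schwarz inequality, \eqref{gram} and \eqref{negmom}, the event $\{\Delta>c'\}$ contributes at most $Ce^{CA-cp}\lesssim1/p$ to \eqref{replica}.
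\end{proof}

\begin{lemma}[Change of parameter]\label{lem:change}
Let $h$ be a statistic with values in $[0,1]$. If $\|b-b'\|\le2r_n$, then $\Ep_{b'}h\le C(\Ep_bh+n^{-1})$. If $h$ is $S$-invariant, then for every distribution $\nu$ on $\R^p$,
\begin{equation}\label{transfer}
\Ep_{b_0}h\le C\Big(\frac1{\nu(\mathcal U)}\int\Ep_bh\,d\nu(b)+\frac1n\Big),
\end{equation}
where $\mathcal U:=\{b:\|\theta-\theta_0\|\le r_n,\ |\|\xi\|-\|\xi_0\||\le r_n\}$.
\end{lemma}

\begin{proof}
Let $r=\log n$. Convexity of $\eta\mapsto\log f(y\mid\eta)+C_1\eta^2/2$ gives
\[
f(y\mid\eta')^rf(y\mid\eta)^{1-r}\le f\big(y\mid\eta+r(\eta'-\eta)\big)\,e^{C_1r^2(\eta'-\eta)^2/2}.
\]
Integrating over $y$ and multiplying over the observations yields $\Ep_b(dP_{b'}/dP_b)^r\le e^{Lr^2\|b-b'\|^2/2}$. By H\"older's inequality,
\[
\Ep_{b'}h\le e^{2L}(\Ep_bh)^{1-1/r}\le e^{2L+1}(\Ep_bh+n^{-1}).
\]
If $h$ is $S$-invariant, $\Ep_bh$ depends on $\xi$ only through $\|\xi\|$. So $\Ep_{b_0}h\le C(\Ep_bh+n^{-1})$ for all $b\in\mathcal U$, and we average over $\mathcal U$.
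\end{proof}

In applying this lemma we use a consequence of Stirling's formula. For $g$ bounded above and below, the density of the norm of a $\N(0,gI_d)$ vector is bounded below at points within $O(1)$ of $\sqrt{gd}$.

For the last lemma, let $J(\gamma):=\Ep[Z_1G(\gamma Z_1)]$ with $Z_1\sim\N(0,1)$. The function $G$ is continuous by Scheff\'e's lemma. Writing $\varphi_1$ for the standard normal density, we have
\[
J'(\gamma)=\gamma^{-3}\int x^2\varphi_1(x/\gamma)\,dG(x)=\gamma^{-1}\Ep[(Z_1^3-2Z_1)G(\gamma Z_1)].
\]
Hence $J$ and $J'$ are positive and continuous on $(0,\infty)$, and $\gamma J'(\gamma)$ is bounded. Let $\mathbf t:=(t(Y_i))_{i\le n}$ and $\kappa:=p/n$, and define
\[
u^*:=W^\top\mathbf t,\qquad Q:=(\|u^*\|^2-\kappa\|\mathbf t\|^2)/n.
\]
Put $\kappa':=1-\kappa$ in case (I) and $\kappa':=1$ in case (II).

\begin{lemma}[Moment statistics]\label{lem:mom}
Let $b\ne0$, $\gamma=\|b\|/\sqrt n$ and $\delta\le s\le1/4$, and put $a^*:=\ip{u^*}{b}/\|b\|^2$. With $P_b$-probability at least $1-Ce^{-cns^2}$,
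\[
|\gamma a^*-J(\gamma)|\le Cs,\qquad |Q-\kappa'J(\gamma)^2|\le Cs,\qquad \|u^*_S-a^*\theta\|\le Cs\sqrt n.
\]
\end{lemma}

\begin{proof}
For the first two bounds we may drop the conditioning on $\|W\|$. Then $Wb=\gamma'Z$ with $Z\sim\N(0,I_n)$, where $\gamma'=\gamma\sqrt n/\|Z\|$ in case (I) and $\gamma'=\gamma$ in case (II). Each estimate below holds with the stated probability.

We have $|\|Z\|/\sqrt n-1|\le s$, so $\gamma'$ lies between $\gamma_-:=\gamma(1-2s)$ and $\gamma_+:=\gamma(1+2s)$. Hoeffding's inequality, given $Z$, shows that
\[
n^{-1}\ip{\mathbf t}{Z}=n^{-1}\sum_iZ_iG(\gamma'Z_i)+O(s).
\]
The average on the right is monotone in $\gamma'$. At $\gamma_\pm$ it is an average of independent sub-Gaussian variables, so it equals $J(\gamma_\pm)+O(s)=J(\gamma)+O(s)$. Since $\gamma a^*=(\gamma'/\gamma)n^{-1}\ip{\mathbf t}{Z}$, the first bound follows.

Given $(Wb,Y)$, the restriction of $W$ to $b^\perp$ is a uniform orthonormal frame in $(Wb)^\perp$ in case (I), and a Gaussian matrix in case (II). Thus the squared norm of the component of $u^*$ orthogonal to $b$ is distributed as
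\[
\big(\|\mathbf t\|^2-n(\gamma a^*)^2\big)\,\mathrm{Beta}\big(\tfrac{p-1}2,\tfrac{n-p}2\big)
\qquad\text{or}\qquad\|\mathbf t\|^2\chi^2_{p-1}/n,
\]
respectively. The beta variable and $\chi^2_{p-1}/n$ are both $\kappa+O(s)$. The component along $b$ has squared norm $n(\gamma a^*)^2$. This gives the second bound.

The third bound follows from \eqref{decomp}, since $u^*$ is equivariant, $\|u^*\|\le C_0\sqrt n$, and $\|\zeta_S\|\le C(\sqrt{k/p}+s)\le Cs$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

Let $P^{\mathrm{iso}}:=\int P_b\,\varphi_{g_0}(b)\,db$ be the law of the data when $b$ is drawn from $\N(0,g_0I_p)$.

\subsubsection*{Step 1: The oracle posterior}

Let $e(D)$ be an equivariant vector of norm at most one, and put $M_2:=\int\|b\|^2d\mu_{g_0}$. Draw $b\sim\N(0,g_0I_p)$ and $D\sim P_b$, so that $b\mid D\sim\mu_{g_0}$. Apply Lemma \ref{lem:lc}(i) to $\|b\|$ under the prior, and to $\|b\|$ and $\ip{b}{e}$ under the posterior, using \eqref{curv}. With $\bar b:=\|b_0\|b/\|b\|$, we find that
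\begin{equation}\label{nishi}
\big|M_2^{1/2}-\|b_0\|\big|\le C\delta\sqrt n,\qquad |\ip{\bar b-m}{e}|\le C\delta\sqrt n,
\end{equation}
except with probability $Cn^{-2}$.

By rotation invariance, the $P_b$-probability that \eqref{nishi} fails depends only on $\|b\|$. The prior gives mass at least $cr_n$ to $\{|\|b\|-\|b_0\||\le r_n\}$. So there is a point $b$ on the ray through $b_0$, within distance $r_n$ of $b_0$, for which the failure probability is at most $C/n$. By Lemma \ref{lem:change}, \eqref{nishi} holds with $\bar b=b_0$ with high probability.

The first inequality in \eqref{nishi} gives
\[
p^{-1}\tr\Cov(\mu_{g_0})=(M_2-\|m\|^2)/p=g_0(1-q)+O(\delta),
\]
so $q\le1-c$ by Lemma \ref{lem:lc}(ii). Take $e=u^*/\|u^*\|$. Lemma \ref{lem:mom}, with $s$ a large multiple of $\delta$, gives $\ip{b_0}{e}\ge c\sqrt n$. Hence $\|m\|\ge c\sqrt n$, that is, $q\ge c$. We conclude that, for suitable constants, the event
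\[
\mathcal G:=\{c_2\le q\le1-c_2,\ |M_2/p-g_0|\le C\delta\}
\]
holds with high probability. This event is invariant under all rotations of the data. Taking $e=m/\|m\|$ shows that, with high probability,
\begin{equation}\label{aq}
\ip{m}{b_0}/\|b_0\|^2=q+O(\delta).
\end{equation}

We also need stability in $g$. Differentiating in $\lambda=1/g$ and using Lemma \ref{lem:lc}(i), we get
\[
\Big|\frac d{d\lambda}\int\|b\|^2d\mu_g\Big|\le2g\int\|b\|^2d\mu_g,\qquad
\Big\|\frac{dm_g}{d\lambda}\Big\|\le g\Big(\int\|b\|^2d\mu_g\Big)^{1/2}.
\]
Consequently, on $\mathcal G$ and uniformly over $|g-g_0|=O(\delta)$,
\begin{equation}\label{stab}
\|m_g-m\|=O(\delta\sqrt p),\qquad p^{-1}\tr\Cov(\mu_g)=\sigma^2+O(\delta).
\end{equation}

\subsubsection*{Step 2: The sampling distribution of the center}

Write $m=ab_0+s\zeta$ as in \eqref{decomp}. Then $q$ is a function of $(a,s)$. By Step 1, with high probability,
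\[
c_2\le q\le1-c_2,\qquad a=q+O(\delta),\qquad s^2=pg_0(q-a^2)=p\{q^2v+O(\delta)\}.
\]
Condition on such a value of $(a,s)$. We have $\tilde\theta=(a/q)\theta_0+(s/q)\zeta_S$. By the bound from \cite{DF}, the law of $\tilde\theta$ is within $O(k/p)$ in total variation of
\[
\N\Big(\frac aq\theta_0,\ \frac{s^2}{q^2(p-1)}\Big(I_k-\frac{\theta_0\theta_0^\top}{\|b_0\|^2}\Big)\Big).
\]
By Pinsker's inequality, this law is within $O(\delta\|\theta_0\|+\delta\sqrt k+\|\theta_0\|^2/n)=O(A\delta)$ of $\N(\theta_0,vI_k)$. Hence
\[
U:=v^{-1/2}(\tilde\theta-\theta_0)
\]
is within $O(A\delta)$ of $\N(0,I_k)$, which proves \eqref{bvm2}.

Moreover, $\|\zeta_S\|\le C\delta$ with high probability. So, for a suitable constant $C$, the event
\[
\mathcal H:=\mathcal G\cap\{\|\tilde\theta-\theta_0\|\le C\sqrt{k\log n}\}
\]
holds with high probability. On $\mathcal H$ we have $\|z\|^2\le CA$.

\subsubsection*{Step 3: Localization of the posterior}

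We show that there is a constant $c_3$ such that, with high probability,
\begin{equation}\label{loc}
\Pi(\mathcal B^c\mid D)\le n^{-1},\qquad
\mathcal B:=\{\|\theta\|^2\le c_3A,\ |g-g_0|\le c_3\delta\}.
\end{equation}

For $g\in[g_0,g_0+n^{-1/2}]$ we have $\|\xi_0\|=\sqrt{g(p-k)}+O(1)$, because $A\le\sqrt n$. Conditions \ref{c4} and \ref{c5}, together with $\omega_\pi\le1/2$, therefore give
\[
\Pi(\mathcal U)\ge e^{-Cn\delta^2}.
\]
Let $s=c_4\delta$, with $c_4$ to be chosen. Consider the $S$-invariant test that rejects when
\[
|Q-\kappa'J(\gamma_0)^2|>C's\qquad\text{or}\qquad\|u^*_S\|>C'(\|\theta_0\|+s\sqrt n).
\]
If $C'$ is large, Lemma \ref{lem:mom} bounds its probability of rejection under $P_{b_0}$ by $Ce^{-cns^2}$. If $C''$ is then large, the same bound holds for its probability of acceptance under every $b$ in
\[
\mathcal B_1:=\big\{|\|b\|/\sqrt n-\gamma_0|>C''s\big\}\cup\big\{\|\theta\|>C''(\|\theta_0\|+s\sqrt n)\big\}.
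\]
On the first set, this follows because $J$ is increasing and $(J^2)'$ is bounded below near $\gamma_0$. Off the first set, $a^*\ge c$, and the third inequality of Lemma \ref{lem:mom} applies.

Next, the set $\mathcal B_2:=\{|\|\xi\|^2/(g(p-k))-1|>s\}$ has prior probability at most $2e^{-cns^2}$. Let $h$ be the indicator that the test accepts and $\Pi(\mathcal B_1\cup\mathcal B_2\mid D)>1/n$. It is $S$-invariant. By Markov's inequality and the definition of the posterior,
\[
\int\Ep_bh\,d\Pi\le n\int_{\mathcal B_1\cup\mathcal B_2}P_b(\text{the test accepts})\,d\Pi\le Cne^{-cns^2}.
\]
For large $c_4$, \eqref{transfer} with $\nu$ the prior of $b$ gives $\Ep_{b_0}h\le C/n$. Outside $\mathcal B_1\cup\mathcal B_2$ we have $\|\theta\|^2=O(A)$ and $g=g_0+O(s+A/n)=g_0+O(\delta)$. This proves \eqref{loc}.

We take $c_1$ and then $c_3$ large enough that, on $\mathcal H$, the ball $\{\|\theta-\theta_0\|\le c_1\sqrt{k\log n}\}$ has $\N(\tilde\theta,vI_k)$-probability at least $1-1/n$ and lies in $\{\|\theta\|^2\le c_3A\}$. Later enlargements of $c_1$ only weaken the theorems.

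\subsubsection*{Step 4: Reduction to the marginal of an isotropic posterior}

Let $\bar\mu$ be the posterior of $b$ when $b\mid g\sim\N(0,gI_p)$ and $g$ has the distribution $\Pi_g$ restricted to $|g-g_0|\le c_3\delta$. It is a mixture of the measures $\mu_g$, with weights that are invariant under all rotations of the data. Let $\bar\psi$ and $\psi_0$ be the marginal densities of $\theta$ under $\bar\mu$ and $\mu_{g_0}$. On $\mathcal G$, define relative errors by
\[
\bar\psi(\theta)=\varphi_{\sigma^2}(\theta-z)\{1+\bar e(\theta)\},\qquad
\psi_0(\theta_0)=\varphi_{\sigma^2}(\theta_0-z)(1+e_0).
\]

On $\mathcal B$ we have
\[
\varphi_g(\xi)=\frac{\varphi_g(b)}{\varphi_g(\theta)}=\frac{\varphi_g(b)}{\varphi_{g_0}(\theta)}\,e^{O(A\delta)}.
\]
Also $\varphi_{\sigma^2}(\theta-z)/\varphi_{g_0}(\theta)$ is proportional to $\varphi_v(\theta-\tilde\theta)$ as a function of $\theta$, because $\sigma^{-2}-g_0^{-1}=v^{-1}$ and $vz/\sigma^2=\tilde\theta$. Hence the posterior density of $\theta$, conditioned on $\mathcal B$, is proportional to
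\[
\psi^\dagger(\theta):=1\{\|\theta\|^2\le c_3A\}\,\frac{\tilde\pi(\theta)}{\tilde\pi(\theta_0)}\,e^{O(A\delta)}\{1+\bar e(\theta)\}\,\varphi_v(\theta-\tilde\theta).
\]
The total variation distance between its normalization and $\N(\tilde\theta,vI_k)$ is at most $\int|\psi^\dagger(\theta)-\varphi_v(\theta-\tilde\theta)|\,d\theta$.

Let $\Delta_{\TV}$ be the distance inside the expectation in \eqref{bvm1}. Using $\tilde\pi\le C_1\tilde\pi(\theta_0)$ and the last paragraph of Step 3, we find that on $\mathcal H$ and the event in \eqref{loc},
\begin{equation}\label{tvbound}
\Delta_{\TV}\le C(\epsilon^\circ+\mathcal E),\qquad
\epsilon^\circ:=\omega_\pi(c_1\sqrt{k\log n})+A\delta\le\epsilon_n,
\end{equation}
where
\[
\mathcal E:=\min\Big\{1,\int_{\|\theta\|^2\le c_3A}|\bar e(\theta)|\,\varphi_v(\theta-\tilde\theta)\,d\theta\Big\}.
\]
The variables $\mathcal E$, $U$ and $1_{\mathcal H}$ are $S$-invariant.

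\subsubsection*{Step 5: Bounding $\mathcal E$ under the frequentist law}

Under $P^{\mathrm{iso}}$ we may write $D=O\cdot D'$, where $D'\sim P^{\mathrm{iso}}$ and $O$ is an independent uniform orthogonal matrix. The event $\mathcal G$ and the numbers $q,\sigma,v$ depend only on $D'$. The first $k$ rows of $O$ form a matrix $E^\top$ as in Lemma \ref{lem:marg}. The densities $\bar\psi$ and $\psi_0$ are those of $E^\top b$ under the posteriors computed from $D'$, and $z=E^\top m(D')$. By \eqref{curv} and \eqref{stab}, the lemma applies to both posteriors. Using Jensen's inequality for $\mathcal E$, we obtain on $\mathcal H$
\begin{equation}\label{cond}
\Ep^{\mathrm{iso}}[\mathcal E^2\mid D',z]\le CA^2\delta^2,\qquad
\Ep^{\mathrm{iso}}[e_0^2\mid D',z]\le CA^2\delta^2.
\end{equation}

Now let $P^*$ be the law of the data when $\theta=\theta_0$ and $\xi\sim\N(0,g_0I_{p-k})$. By Bayes' formula, on $\mathcal G$,
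\[
\frac{dP^*}{dP^{\mathrm{iso}}}=\frac{\psi_0(\theta_0)}{\varphi_{g_0}(\theta_0)}
=\frac{\varphi_{\sigma^2}(\theta_0-z)}{\varphi_{g_0}(\theta_0)}\,(1+e_0).
\]
By \eqref{gaussdens} with $r=1$, the $P^{\mathrm{iso}}$-density of $z$ given $D'$ is at most $2\varphi_{g_0q}(z)$ on $\mathcal H$. Furthermore,
\[
\varphi_{g_0q}(z)\,\frac{\varphi_{g_0(1-q)}(\theta_0-z)}{\varphi_{g_0}(\theta_0)}=\varphi_{g_0q(1-q)}(z-q\theta_0),
\]
and if $z$ has the density on the right, then $U\sim\N(0,I_k)$. Since $\mathcal E\le1$, \eqref{cond} gives, on $\mathcal H$,
\[
\Ep^{\mathrm{iso}}[(1+e_0)\mathcal E^2\mid D',z]\le\Ep^{\mathrm{iso}}[\mathcal E^2+|e_0|\mathcal E\mid D',z]\le CA^2\delta^2.
\]
Combining these facts, for every measurable $h:\R^k\to[0,\infty)$ we have
\begin{equation}\label{star}
\Ep^*[1_{\mathcal H}\,\mathcal E^2h(U)]\le CA^2\delta^2\int h\,d\N(0,I_k).
\end{equation}
In particular $\Ep^*[1_{\mathcal H}\mathcal E]\le CA\delta$.

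The distribution of $b$ that defines $P^*$ gives mass at least $cr_n$ to $\mathcal U$. So \eqref{transfer} shows that every $S$-invariant statistic $h$ with values in $[0,1]$ satisfies
\begin{equation}\label{back}
\Ep_{b_0}h\le C\big(\sqrt{\log n}\;\Ep^*h+n^{-1}\big).
\end{equation}
Thus $\Ep_{b_0}[1_{\mathcal H}\mathcal E]\le CA\delta\sqrt{\log n}\le C\epsilon_n$. Together with \eqref{tvbound}, this proves \eqref{bvm1}. \qed

\subsection{Proof of Theorem \ref{thm1}}

Put $\ell_k:=\sqrt{\log(ek)}$.

\subsubsection*{Step 1: The radius}

If $\Delta_{\TV}\le1/4$, each posterior median satisfies
\[
|\hat\beta_j-\tilde\beta_j|\le C\Delta_{\TV}(v\Omega_{jj})^{1/2}.
\]
So $I(\hat\beta,\hat R_\alpha)$ lies between the two rectangles $I(\tilde\beta,\hat R_\alpha\pm C\Delta_{\TV}\sqrt v)$. Its posterior probability is $1-\alpha$, and $F$ is $C\ell_k$-Lipschitz. Therefore
\begin{equation}\label{radius}
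\big|F(\hat R_\alpha/\sqrt v)-(1-\alpha)\big|\le C\ell_k\Delta_{\TV}.
\end{equation}
This also holds trivially if $\Delta_{\TV}>1/4$. Since $v$ is bounded above and below, the bounds on $\hat R_\alpha$ follow from \eqref{bvm1} and Markov's inequality.

\subsubsection*{Step 2: The coverage error}

Let
\[
V:=F\Big(\max_{j\in S}\frac{|\tilde\beta_j-\beta_{0,j}|}{(v\Omega_{jj})^{1/2}}\Big),\qquad d:=|V-(1-\alpha)|.
\]
The variable $V$ is a function of $U$, and it is uniform on $[0,1]$ when $U\sim\N(0,I_k)$. By Step 1, the events $\{\beta_{0,S}\in I(\hat\beta,\hat R_\alpha)\}$ and $\{V\le1-\alpha\}$ agree unless $d\le C\ell_k\Delta_{\TV}$. By \eqref{bvm2}, $P_{b_0}(V\le1-\alpha)=1-\alpha+O(\epsilon_n)$.

In view of \eqref{tvbound}, it remains to bound, for a suitable constant $c_5$,
\[
P_{b_0}(d\le c_5\ell_k\epsilon^\circ)+P_{b_0}\big(\mathcal H,\ c_5\ell_k\epsilon^\circ<d\le c_5\ell_k\mathcal E\big).
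\]
The first term is $O(\ell_k\epsilon_n)$ by \eqref{bvm2}. By \eqref{star}, the $P^*$-probability of the second event is at most
\[
\Ep^*\Big[1_{\mathcal H}\,\mathcal E^2\,\frac{(c_5\ell_k)^2}{d^2}\,1\{d>c_5\ell_k\epsilon^\circ\}\Big]
\le C\,\frac{A^2\delta^2\ell_k}{\epsilon^\circ}\le C\ell_kA\delta.
\]
This event is $S$-invariant, so \eqref{back} bounds its $P_{b_0}$-probability by $C\ell_kA\delta\sqrt{\log n}\le C\ell_k\epsilon_n$. \qed

\section{Conclusion}

The agreement between Bayesian and frequentist inference does not require posterior contraction, a negligible prior, or a usable MLE. For log-concave regression with Gaussian covariates in proportional dimension, a mixture of $g$-priors on the nuisance coefficients makes ordinary credible rectangles valid and efficient, with polynomially small coverage errors.

We have not treated coefficients of constant order, for which the uncertainty in the signal strength should contribute to the limit. Nor have we treated an unknown intercept, or designs that are not rotation invariant.

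\appendix
\section{Proofs for Section \ref{sec:app}}

\subsection{Proof of Corollary \ref{cor}}

We may assume that the asserted bound is less than one. Then $k=o(n)$, $\delta$ is small, and $\|\beta_{0,S}\|\le1$. In case (I),
\[
\gamma_0^2\sim(\beta_0^\top\Sigma\beta_0)\chi_n^2/n,
\]
and $\Omega^{-1}$ is Wishart with $n-p+k\ge\kappa_0n$ degrees of freedom and scale matrix $\{(\Sigma^{-1})_{SS}\}^{-1}$. Hence, in both cases, $\gamma_0$ and the eigenvalues of $n\Omega$ are bounded above and below with probability at least $1-Ce^{-cn}$.

For such $M$, Conditions \ref{c3}--\ref{c5} hold with a larger constant. Also $\|\theta_0\|^2\lesssim n\|\beta_{0,S}\|^2$ and $\omega_\pi(c_1\sqrt{k\log n})\lesssim\delta$. Apply Theorem \ref{thm1} and integrate over $M$. \qed

\subsection{Proof of Proposition \ref{prop:eff}}

(a) Let $\Pi'$ be the prior \eqref{prior} in which $\theta$ is uniform on the ball of radius $\log n$ and $g$ is uniform on $\{g:|(gp/n)^{1/2}-\gamma_*|\le\rho/2\}$. Draw $\beta_0$ from $\Pi'$. With probability tending to one, $\beta_0\in\Theta_n$, and $\Pi'$ satisfies Conditions \ref{c4} and \ref{c5} at $\beta_0$ with $\omega_\pi(c_1\sqrt{k\log n})=0$.

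For such $\beta_0$, Theorem \ref{thm2} applies to both priors, with the same $\tilde\beta$ and $v$. By Anderson's lemma \cite{Anderson}, a Gaussian distribution gives a translate of a symmetric convex set at most the mass that it gives the translate centered at its mean. So
\[
\Pi'_S\{I(\check\beta_S,\lambda\hat R_\alpha)\mid D\}\le F(\lambda\hat R_\alpha/\sqrt v)+o_P(1).
\]
The function $F$ depends only on the correlation matrix of $\Omega$. It is strictly increasing and depends continuously on that matrix, which ranges over a compact set once singular matrices are included. Hence \eqref{radius} gives $\hat R_\alpha/\sqrt v=F^{-1}(1-\alpha)+o_P(1)$. By the same compactness, $F(\lambda F^{-1}(1-\alpha))$ stays away from $1-\alpha$.

These statements are uniform in $\beta_0$. The $\Pi'$-average of $\Pr\{\beta_{0,S}\in I(\check\beta_S,\lambda\hat R_\alpha)\}$ equals the $\Pi'$-average of the expected posterior probability above. This proves (a).

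(b) The vector $u=T\check\beta$ is equivariant. Apply \eqref{nishi} with $k=0$, $\bar b=b_0$ and $e=u/\|u\|$. With high probability,
\[
\|b_0\||\cos\vartheta|\le\|m\|+C\delta\sqrt n,
\]
so $\cos^2\vartheta\le q+C\delta$. Since $q\ge c_2$, we get
\[
g_0\tan^2\vartheta\ge g_0\{(q+C\delta)^{-1}-1\}\ge v-C\delta. \qed
\]

\subsection{Proof of Proposition \ref{prop:all}}

Use Steps 1 and 3 of the proof of Theorem \ref{thm2} with $k=0$. By \eqref{loc}, $\hat g=g_0+O(\delta)$ with high probability. The statistic $\hat g$ is rotation invariant, so $m_{\hat g}$ is equivariant. Write $m_{\hat g}=ab_0+s\zeta$ as in \eqref{decomp}. By \eqref{aq} and \eqref{stab}, with high probability,
\[
\hat q=q+O(\delta),\qquad a/\hat q=1+O(\delta),\qquad s/(\hat q\sqrt{\hat v})=\sqrt p\,\{1+O(\delta)\}.
\]

Let $e_j$ be the unit vector such that $\beta_j/w_j=\ip{e_j}{T\beta}$ for all $\beta$, and put $\tau:=\max_j|\ip{e_j}{b_0}|=\max_j|\beta_{0,j}|/w_j$. Represent $\zeta$ as the normalized projection of $Z\sim\N(0,I_p)$ onto $b_0^\perp$. With high probability,
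\[
\|Z\|=\sqrt p\,\{1+O(\delta)\},\qquad \frac{|\ip{Z}{b_0}|}{\|b_0\|^2}\le C\delta,\qquad \max_j|\ip{e_j}{Z}|\le C\sqrt{\log n}.
\]
Consequently, uniformly in $j$,
\[
\frac{(\bar\beta_{\hat g})_j/\hat q-\beta_{0,j}}{\hat v^{1/2}w_j}
=\frac{\ip{e_j}{m_{\hat g}/\hat q-b_0}}{\hat v^{1/2}}
=\ip{e_j}{Z}+O\big(\delta(\tau+\sqrt{\log n})\big).
\]
The vector $(\ip{e_j}{Z})_{j\le p}$ has the law of $(N_j/w_j)_{j\le p}$. By Nazarov's inequality, the coverage error is at most $C\delta(\tau+\sqrt{\log n})\sqrt{\log p}+C/n$. \qed

\begin{thebibliography}{99}\small
\bibitem{Anderson} Anderson, T. W. (1955). The integral of a symmetric unimodal function over a symmetric convex set and some probability inequalities. \emph{Proc. Amer. Math. Soc.} \textbf{6}, 170--176.
\bibitem{AL} Aronow, P. M. and Lopatto, P. (2026). Optimal central limit theorem for bounded random variables in high dimensions. arXiv:2609.07067.
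\bibitem{BGL} Bakry, D., Gentil, I. and Ledoux, M. (2014). \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer.
\bibitem{BKMMZ} Barbier, J., Krzakala, F., Macris, N., Miolane, L. and Zdeborov\'a, L. (2019). Optimal errors and phase transitions in high-dimensional generalized linear models. \emph{Proc. Natl. Acad. Sci. USA} \textbf{116}, 5451--5460.
\bibitem{BPS} Barbier, J., Panchenko, D. and S\'aenz, M. (2022). Strong replica symmetry for high-dimensional disordered log-concave Gibbs measures. \emph{Inf. Inference} \textbf{11}, 1079--1108.
\bibitem{Bellec} Bellec, P. C. (2022). Observable adjustments in single-index models for regularized M-estimators. arXiv:2204.06990.
\bibitem{Bontemps} Bontemps, D. (2011). Bernstein--von Mises theorems for Gaussian regression with increasing number of regressors. \emph{Ann. Statist.} \textbf{39}, 2557--2584.
\bibitem{CS} Cand\`es, E. J. and Sur, P. (2020). The phase transition for the existence of the maximum likelihood estimate in high-dimensional logistic regression. \emph{Ann. Statist.} \textbf{48}, 27--42.
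\bibitem{CN} Castillo, I. and Nickl, R. (2014). On the Bernstein--von Mises phenomenon for nonparametric Bayes procedures. \emph{Ann. Statist.} \textbf{42}, 1941--1969.
\bibitem{CSV} Castillo, I., Schmidt-Hieber, J. and van der Vaart, A. (2015). Bayesian linear regression with sparse priors. \emph{Ann. Statist.} \textbf{43}, 1986--2018.
\bibitem{CLM} Chen, X., Liu, L. and Mukherjee, R. (2024). Method-of-moments inference for GLMs and doubly robust functionals under proportional asymptotics. arXiv:2408.06103.
\bibitem{Nazarov} Chernozhukov, V., Chetverikov, D. and Kato, K. (2017). Detailed proof of Nazarov's inequality. arXiv:1711.10696.
\bibitem{CCKK} Chernozhukov, V., Chetverikov, D., Kato, K. and Koike, Y. (2026). Sharp high-dimensional Gaussian approximations over rectangles without covariance restrictions. arXiv:2611.21474.
\bibitem{DF} Diaconis, P. and Freedman, D. (1987). A dozen de Finetti-style results in search of a theory. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{23}, 397--423.
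\bibitem{Dicker} Dicker, L. H. (2014). Variance estimation in high-dimensional linear models. \emph{Biometrika} \textbf{101}, 269--284.
\bibitem{Eaton} Eaton, M. L. (1989). \emph{Group Invariance Applications in Statistics}. Institute of Mathematical Statistics.
\bibitem{Ghosal} Ghosal, S. (2000). Asymptotic normality of posterior distributions for exponential families when the number of parameters tends to infinity. \emph{J. Multivariate Anal.} \textbf{74}, 49--68.
\bibitem{GV} Ghosal, S. and van der Vaart, A. (2017). \emph{Fundamentals of Nonparametric Bayesian Inference}. Cambridge University Press.
\bibitem{HL} Hall, P. and Li, K.-C. (1993). On almost linearity of low dimensional projections from high dimensional data. \emph{Ann. Statist.} \textbf{21}, 867--889.
\bibitem{Katsevich1} Katsevich, A. (2023). Improved dimension dependence in the Bernstein von Mises theorem via a new Laplace approximation bound. arXiv:2308.06899.
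\bibitem{Katsevich2} Katsevich, A. (2023). Tight bounds on the Laplace approximation accuracy in high dimensions. arXiv:2305.17604.
\bibitem{LiLu} Li, H. and Lu, X. (2026). Bernstein--von Mises theorem for sparse generalized linear models. arXiv:2605.27137.
\bibitem{Liang} Liang, F., Paulo, R., Molina, G., Clyde, M. A. and Berger, J. O. (2008). Mixtures of $g$ priors for Bayesian variable selection. \emph{J. Amer. Statist. Assoc.} \textbf{103}, 410--423.
\bibitem{LM} Lopes, M. E. and Masini, R. (2026). High-dimensional Gaussian and bootstrap approximation: near $1/\sqrt n$ rates with general covariance. arXiv:2611.17923.
\bibitem{SS} S\'aenz, M. and Sur, P. (2026). Characterizing finite-dimensional posterior marginals in high-dimensional GLMs via leave-one-out. arXiv:2601.00091.
\bibitem{Spokoiny} Spokoiny, V. (2013). Bernstein--von Mises theorem for growing parameter dimension. arXiv:1302.3430.
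\bibitem{Sudakov} Sudakov, V. N. (1978). Typical distributions of linear functionals in finite-dimensional spaces of high dimension. \emph{Dokl. Akad. Nauk SSSR} \textbf{243}, 1402--1405.
\bibitem{SC} Sur, P. and Cand\`es, E. J. (2019). A modern maximum-likelihood theory for high-dimensional logistic regression. \emph{Proc. Natl. Acad. Sci. USA} \textbf{116}, 14516--14525.
\bibitem{vdV} van der Vaart, A. W. (1998). \emph{Asymptotic Statistics}. Cambridge University Press.
\bibitem{Yang} Yang, D. (2019). Posterior asymptotic normality for an individual coordinate in high-dimensional linear regression. \emph{Electron. J. Stat.} \textbf{13}, 3082--3094.
\bibitem{YK} Yano, K. and Kato, K. (2020). On frequentist coverage errors of Bayesian credible sets in moderately high dimensions. \emph{Bernoulli} \textbf{26}, 616--641. arXiv:1803.03450.
\bibitem{Zellner} Zellner, A. (1986). On assessing prior distributions and Bayesian regression analysis with $g$-prior distributions. In \emph{Bayesian Inference and Decision Techniques}, 233--243. North-Holland.
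\bibitem{ZSC} Zhao, Q., Sur, P. and Cand\`es, E. J. (2022). The asymptotic distribution of the MLE in high-dimensional logistic models: arbitrary covariance. \emph{Bernoulli} \textbf{28}, 1835--1861.
\end{thebibliography}

\end{document}
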